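# Milnor–Witt K-theory and the Milnor conjecture for all local rings in which 2 is invertible

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gille, Scully and Zhong proved that $K^{MW}_n(R)$ is the fibre product of $K^M_n(R)$ and $I^n(R)$ when $R$ is a local ring containing an infinite field of characteristic not 2. We prove this for every local ring in which 2 is invertible, and we prove the Milnor conjecture for the same rings. We also show that the fibre product theorem fails for some local ring over every residue field of characteristic 2.

## 1. Introduction

Let $R$ be a commutative local ring with maximal ideal $\mathfrak m$ and residue field $\kappa$. The graded ring $K^{MW}_*(R)$ is generated by elements $[a]$ of degree 1, for $a\in R^\times$, and a central element $\eta$ of degree $-1$. The relations are
$$[ab]=[a]+[b]+\eta[a][b],\qquad [a][1-a]=0\quad(a,1-a\in R^\times),\qquad \eta h=0,$$
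where $h=2+\eta[-1]$. Put
$$K^M_*=K^{MW}_*/(\eta),\qquad K^W_*=K^{MW}_*/(h),\qquad k_*=K^M_*/2,\qquad H^n(R)=H^n_{\text{ét}}(R,\mathbb Z/2).$$
Symbols in $k_*$ are written $\{a_1,\dots,a_n\}$, and $\rho=\{-1\}$.

Let $I^n(R)$ be the $n$th power of the fundamental ideal in the Witt ring $W(R)$ of symmetric bilinear forms, with $I^n=W$ for $n\le0$. Sending $[a]$ to $\langle a\rangle-1\in I^1$ and $\eta$ to $1\in I^{-1}$ gives maps
$$\Theta_n:K^W_n(R)\twoheadrightarrow I^n(R),\qquad \Phi_n:K^{MW}_n(R)\to I^n(R)\times_{I^n(R)/I^{n+1}(R)}K^M_n(R).$$

**Theorem A.** *Let $R$ be any local ring in which 2 is invertible. For every integer $n$:*

1. *$\Phi_n$ is an isomorphism;*
2. *$\Theta_n$ is an isomorphism;*
3. *the natural maps $k_n(R)\to I^n(R)/I^{n+1}(R)$ and $k_n(R)\to H^n(R)$ are isomorphisms.*

**Theorem B.** *Let $\kappa$ be any field of characteristic 2 and $R=\kappa[x_1,\dots,x_9]/(x_1,\dots,x_9)^3$. Then $\Phi_8$ is not injective.*

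Thus the fibre product theorem holds for all local rings with residue field $\kappa$ if and only if $\operatorname{char}\kappa\ne2$.

### Previous results

For fields, (1) and (2) are due to Morel [M], and to Carlier [C] in characteristic 2. Gille, Scully and Zhong [GSZ] proved them for local rings containing an infinite field of characteristic not 2. They also proved (1) for $n\le1$ and (2) for $n\le2$ when $2\in R^\times$ and $|\kappa|\ge5$. Rogers and Schlichting [RS] treated degree 0 for all $\kappa\ne\mathbb F_2$.

Statement (3) is due to Voevodsky [V] and Orlov–Vishik–Voevodsky [OVV] for fields, and to Kerz [K] for local rings containing an infinite field. For general $R$, Jacobson [J] proved $I^n/I^{n+1}\cong H^n$, so the new content of (3) is injectivity. For smooth schemes in mixed characteristic, Lüders [L] reduced Gersten injectivity for Milnor K-theory to discrete valuation rings. He points out that the known finite-coefficient arguments for those rings do not apply to Milnor K-theory.

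Theorem A covers mixed characteristic and all finite residue fields of odd order, including $\mathbb F_3$. It uses the original presentations, not Kerz's improved K-groups.

The main new tool is Lemma 3.1, which replaces a non-unit by a unit in finitely many symbols at once. It gives mod 2 Gersten injectivity for discrete valuation rings containing $1/2$ (§3), and a cubic transfer over small residue fields (§4).

### Results used

In §§2–7, and in the following list, 2 is invertible in every local ring. We write $\langle\!\langle a_1,\dots,a_n\rangle\!\rangle=\bigotimes_i\langle1,-a_i\rangle$.

**(F) Fields.** For a field $F$, the map $k_n(F)\to H^n(F)$ is bijective [V]. If $F$ is finitely generated over $\mathbb Q$, then $I^n(F)$ is torsion free for large $n$ ([OVV], [EKM, §35]). For such $n$, Pfister's local–global principle shows that elements of $I^n(F)$ are determined by their signatures. In particular $I^n(F)=0$ if $F$ has no orderings.

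**(J) Jacobson [J].** For every local ring $R$ and $n\ge0$, there is an isomorphism $I^n(R)/I^{n+1}(R)\to H^n(R)$ sending $\langle\!\langle a_1,\dots,a_n\rangle\!\rangle$ to $(a_1)\cup\dots\cup(a_n)$. In particular $k_n(R)\to H^n(R)$ is onto. If $S$ is a local ring of a smooth $\mathbb Z[1/2]$-algebra, then $W(S)\to W(\operatorname{Frac}S)$ is injective. (For $S\supset\mathbb Q$ this last fact is due to Ojanguren.)

**(RS) Rogers–Schlichting [RS, Theorem 1.3].** The group $GW(R)$ has generators $\langle c\rangle$, $c\in R^\times$, and defining relations
$$\langle ca^2\rangle=\langle c\rangle,\qquad \langle c\rangle+\langle-c\rangle=\langle1\rangle+\langle-1\rangle,\qquad \langle ca\rangle+\langle cb\rangle=\langle c\rangle+\langle cab\rangle\quad(a+b=1).$$

**(P) Pfister forms [GSZ].** Let $n\ge2$. If the pure subform of an $n$-fold Pfister form over $R$ represents the unit $-b$, the form is isometric to some $\langle\!\langle b,b_2,\dots,b_n\rangle\!\rangle$. Two isometric $n$-fold Pfister forms are joined by a chain of moves, each replacing two entries by two entries defining an isometric 2-fold form.

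We also use Kerz's version of the Milnor–Bass–Tate sequence, stated in §5.

## 2. Low degrees

Let $[\![a]\!]$ be the class of $-[a]$ in $K^W_1(R)$. For $n\ge1$, products of $n$ such elements generate $K^W_n(R)$.

**Lemma 2.1.** *The ring $K^W_*(R)$ is commutative, and*
$$[\![a]\!][\![-a]\!]=0,\qquad [\![a]\!]+[\![-a]\!]=[\![-1]\!],\qquad [\![ab^2]\!]=[\![a]\!].$$

*Proof.* This is proved in [GSZ] for $|\kappa|\ge5$. That hypothesis is used only to obtain $[\![a]\!][\![-a]\!]=[\![-a]\!][\![a]\!]=0$ when $\bar a=1$. For $\bar a\ne1$, both equalities follow from $-a=(1-a)/(1-a^{-1})$. For $\bar a=1$, apply that case to $-a$. ∎

**Lemma 2.2.** *$\Theta_2$ is an isomorphism.*

*Proof.* We use Suslin's trick, as in [GSZ]. The set $K^W_2(R)\times R^\times/R^{\times2}$ is an abelian group under
$$(x,a)+(y,b)=(x+y+[\![a]\!][\![b]\!],\,ab).$$
The assignment $\langle c\rangle\mapsto(0,c)$ respects the first two relations of (RS), by Lemma 2.1. For the third, put $u=1-\eta[\![c]\!]$, so that $[\![cx]\!]=[\![c]\!]+u[\![x]\!]$. If $a+b=1$, then
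$$[\![ca]\!][\![cb]\!]=[\![c]\!]^2+u[\![c]\!]\big([\![a]\!]+[\![b]\!]\big)=[\![c]\!][\![cab]\!].$$
We obtain a homomorphism on $GW(R)$ sending $(1-\langle a\rangle)(1-\langle b\rangle)$ to $(-[\![a]\!][\![b]\!],1)$. The rank zero ideal of $GW(R)$ is isomorphic to $I(R)$, so this gives a left inverse of the surjection $\Theta_2$. ∎

We record four consequences.

* **(a)** The ring $k_*(R)=K^W_*(R)/\eta$ is commutative, and $x^2=\rho x$ for $x$ of degree 1.
* **(b)** By (J), $k_n(R)\cong H^n(R)$ for $n\le2$.
* **(c)** If $R$ is regular with fraction field $F$, then $k_2(R)\to k_2(F)$ is injective. Indeed $H^2(R)={}_2\mathrm{Br}(R)$, and $\mathrm{Br}(R)\to\mathrm{Br}(F)$ is injective.
* **(d)** By (P), for $n\ge2$ the product $[\![a_1]\!]\cdots[\![a_n]\!]$ depends only on the isometry class of $\langle\!\langle a_1,\dots,a_n\rangle\!\rangle$.

## 3. Substitutes for non-units

The next lemma uses a norm from an extension with a split point, in the spirit of Gillet's argument for Quillen K-theory [G].

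**Lemma 3.1.** *Let $R\subset R'$ be a finite étale extension of local domains, and put $F'=\operatorname{Frac}R'$. Let $0\ne\pi\in\mathfrak m$, and let $U\subset1+\pi R'$ be finite. There is $\lambda\in R^\times$ such that*
$$\{\lambda,w\}=\{\pi,w\}\ \text{ in }k_2(F')\qquad\text{for all }w\in U.$$

We call $\lambda$ a *substitute for $\pi$ relative to $U$*.

*Proof.* Let $Y$ be the finite étale $R'$-scheme defined by $y_w^2=w$, for $w\in U$. Its Weil restriction to $R$ is $\operatorname{Spec}C$, with $C$ finite étale over $R$.

The point $y_w=1$ of $Y(R'/\pi)$ gives a map $C\to R/\pi$, which lifts to $R/\pi^2$. Hence $C/\pi^2C\cong R/\pi^2\times C_1$. Choose $g\in C$ lifting $(\pi,1)$. Then $N_{C/R}(g)\equiv\pi\pmod{\pi^2}$, so $N_{C/R}(g)=\lambda\pi$ with $\lambda\in R^\times$.

For each $w$, the tautological point of $Y$ makes $C\otimes_RF'$ an algebra over $F'[y]/(y^2-w)$. If $w$ is not a square in $F'$, transitivity of norms shows that $\lambda\pi$ is a norm from $F'(\sqrt w)$. So $\{\lambda\pi,w\}=0$ whether or not $w$ is a square. ∎

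**Proposition 3.2.** *Let $V$ be a discrete valuation ring containing $1/2$, with fraction field $F$. Then $k_*(V)\to k_*(F)$ is injective.*

*Proof.* Let $\alpha\in(V^\times)^{\otimes n}$ vanish in $k_n(F)$. In the mod 2 tensor algebra of $F^\times$, it lies in the ideal generated by finitely many tensors $x\otimes(1-x)$. For each of them, either $x$ and $1-x$ are units, or one of $x$, $1-x$, $1-x^{-1}$ lies in $1+\mathfrak m$. Let $U\subset1+\mathfrak m$ be the finite set of elements arising in this way.

By Lemma 3.1 there is a uniformizer $\pi$ with $\{\pi,w\}=0$ for all $w\in U$. Define $s:F^\times\to V^\times$ by $s(u\pi^i)=u$. Then $\{s(y),w\}=\{y,w\}$ in $k_2(F)$ for all $y\in F^\times$ and $w\in U$.

It follows that $\{s(x),s(1-x)\}=0$ in $k_2(F)$ for each of our elements $x$. This is immediate except when $w=1-x^{-1}\in U$. In that case $1-x=-xw$, and
$$\{s(x),s(1-x)\}=\{s(x),-s(x)\}+\{x,w\}=0.$$
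By (c), these symbols already vanish in $k_2(V)$. Applying $s$ to the expression for $\alpha$ shows that $\alpha=0$ in $k_n(V)$. ∎

## 4. Cubic extensions over a finite residue field

**Proposition 4.1.** *Let $R$ be a regular local ring with finite residue field $\kappa$. Let $R'=R[\theta]$ be defined by a monic cubic that is irreducible modulo $\mathfrak m$. Then $k_*(R)\to k_*(R')$ is injective.*

The ring $R'$ is regular local. Let $\kappa'$ be its residue field and $F'$ its fraction field. Put $A=k_*(R)$ and $B=k_*(R')$. By (b), (c) and corestriction, the maps $A_2\to B_2\to k_2(F')$ are injective. We will construct an $A$-linear retraction $B\to A$.

In a commutative graded $A$-algebra in which $x^2=\rho x$ in degree 1, put
$$Q(\alpha,\beta,\gamma)=(\alpha+\gamma+\rho)(\beta+\gamma+\rho)$$
for elements of degree 1. This expression is symmetric and depends only on the differences of its arguments. If three units satisfy $u+v+v'=0$, then $Q(\{u\},\{v\},\{v'\})=0$ is the Steinberg relation.

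### Step 1. Generic units

Let $L=R+R\theta$. A *point* is a rank one direct summand of $L$, and its *direction* is its reduction modulo $\mathfrak m$. There are $|\kappa|+1\ge4$ directions.

Fix a generator $\ell_i$ of each point $i$. It is a unit of $R'$. Put $d_{ij}=\det(\ell_i,\ell_j)\in R$. This is nonzero for $i\ne j$, and is a unit exactly when the directions differ.

Call $x\in R'^\times$ *generic* if $\bar x\notin\kappa$. Then $\bar x$ generates $\kappa'$, so $\bar x\bar L\not\subset\bar L$. Multiplication by $x$ therefore maps $L$ onto $R'/L$, and its kernel is a point. Thus there is a unique expression
$$x=u\,\ell_i/\ell_j,\qquad u\in R^\times.$$
The two points $i,j$ of $x$ have different directions, and these directions depend only on $\bar x\kappa^\times$.

The group $\kappa'^\times/\kappa^\times$ has odd order. Multiplying by squares therefore shows:

$(*)$ *Every element of $B_1$ is the class of a generic unit having any two prescribed distinct directions.*

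### Step 2. The algebra of a configuration

A *configuration* is a nonempty finite set $S$ of points, with at most two in each direction. Two distinct points with the same direction form a *close pair*. For distinct indices in $S$ we have
$$d_{jk}\ell_i+d_{ki}\ell_j+d_{ij}\ell_k=0,\qquad d_{jk}d_{mi}+d_{ki}d_{mj}+d_{ij}d_{mk}=0.$$
Close pairs are disjoint. So each identity has the form $u+v+v'=0$, with $u\ne0$ and with $v,v'$ units. If the determinant $d_{ij}$ of a close pair occurs in $u$, then $w=-v/v'$ lies in $1+d_{ij}R'$.

For each close pair, choose a substitute $\lambda$ for $d_{ij}$ relative to all the elements $w$ arising in this way. Put $\delta_{ij}=\{\lambda\}$ and $\delta_{ji}=\{-\lambda\}$. For all other pairs put $\delta_{ij}=\{d_{ij}\}$. We call such choices *admissible*. Admissibility is a separate condition on each close pair, and it passes to subsets of $S$.

Replacing determinants by their substitutes does not change the symbol $\{-u/v',w\}=0$ in $k_2(F')$. Hence
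$$Q(\delta_{jk}+\{\ell_i\},\ \delta_{ki}+\{\ell_j\},\ \delta_{ij}+\{\ell_k\})=0\quad\text{in }B_2,\tag{4.1}$$
$$Q(\delta_{jk}+\delta_{mi},\ \delta_{ki}+\delta_{mj},\ \delta_{ij}+\delta_{mk})=0\quad\text{in }A_2.\tag{4.2}$$

Take the $\mathbb F_2$-vector space with basis $e_i$, $i\in S$, and let $E$ be the subspace spanned by the $e_i+e_j$, placed in degree 1. Define $\Lambda_S$ as the quotient of $A\otimes\operatorname{Sym}(E)$ by the elements $x^2+\rho x$, for $x\in E$, and
$$r_{ijk}=Q(\delta_{jk}+e_i,\ \delta_{ki}+e_j,\ \delta_{ij}+e_k).$$
By (4.1), there is an $A$-algebra map $\Lambda_S\to B$ sending $e_i+e_j$ to $\{\ell_i/\ell_j\}$.

**Claim.** *Fix a point $0\in S$. Then $\Lambda_S$ is a free $A$-module on $1$ and the $e_i+e_0$, $i\ne0$.*

For distinct $i,j\neq0$ put $\epsilon_i=e_i+e_0+\delta_{0i}$ and $\mu_{ij}=\delta_{ji}+\delta_{0i}+\delta_{0j}$. Then $\mu_{ji}=\mu_{ij}+\rho$, so $\mu_{ij}\mu_{ji}=0$. The defining relations of $\Lambda_S$ become
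$$\epsilon_i^2=\rho\epsilon_i,\qquad \epsilon_i\epsilon_j=\mu_{ij}\epsilon_i+\mu_{ji}\epsilon_j,\tag{4.3}$$
$$(\epsilon_i+\epsilon_k+\mu_{jk}+\mu_{ji})(\epsilon_j+\epsilon_k+\mu_{ik}+\mu_{ij})=0.\tag{4.4}$$
Equation (4.2) with $m=0$ says that $Q(\mu_{jk},\mu_{ki},\mu_{ij})=0$, that is,
$$\mu_{ij}\mu_{ki}+\mu_{ji}\mu_{kj}=\mu_{ki}\mu_{kj}.$$

Use (4.3) to define a commutative product on the free module $A\oplus\bigoplus_iA\epsilon_i$. For distinct $i,j,k$ we find $(\epsilon_i\epsilon_j)\epsilon_i=\rho\epsilon_i\epsilon_j$ and
$$(\epsilon_i\epsilon_j)\epsilon_k=\mu_{ij}\mu_{ik}\epsilon_i+\mu_{ji}\mu_{jk}\epsilon_j+\mu_{ki}\mu_{kj}\epsilon_k.$$
The last expression is symmetric, so the product is associative. On expanding (4.4) in this algebra, the coefficients of $\epsilon_i,\epsilon_j,\epsilon_k$ cancel, and the constant term is $Q(\mu_{jk},\mu_{ki},\mu_{ij})=0$. This proves the claim.

For a generic unit $x=u\ell_i/\ell_j$ with $i,j\in S$, put $\hat x=\{u\}+e_i+e_j\in\Lambda_S$.

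### Step 3. A module with relations in degrees at most two

The points of any two generic units form a configuration. The claim and $(*)$ therefore give $B_2=A_1B_1$.

Consider the multiplication map $A\otimes_{\mathbb F_2}(B_0\oplus B_1)\to B$. Let $M$ be the quotient of its source by the $A$-submodule generated by its kernel in degrees at most 2. Then $M_n=B_n$ for $n\le2$. We write a dot for the action of $A$ on $M$.

By the claim, $\Lambda_S\to B$ lifts uniquely to a graded $A$-linear map $\tau:\Lambda_S\to M$.

### Step 4. The map $M_3\to B_3$ is injective

Call a triple $(x,y,z)$ of generic units *allowed* if no direction is common to all three. Their points then form a configuration. Make admissible choices and put
$$T(x,y,z)=\tau(\hat x\hat y\hat z)\in M_3.$$
In the algebra of the points of $x$ and $y$ alone, write $\hat x\hat y=\sum a_\nu\beta_\nu$, with $a_\nu\in A_1$ and $\beta_\nu$ of degree 1. If $b_\nu\in B_1$ is the image of $\beta_\nu$, then
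$$T(x,y,z)=\sum_\nu a_\nu\cdot(b_\nu\{z\}).\tag{4.5}$$

*Independence of choices.* A close pair consists of points of two of the three units, say $x$ and $z$. The unit $y$ has no point in that direction. Hence the right side of (4.5) does not involve the substitute for this pair. Changing substitutes one at a time shows that $T$ is well defined. It is visibly symmetric.

*Trilinearity.* Fix $x,y$. Given finitely many $z$ with $(x,y,z)$ allowed, Lemma 3.1 lets us choose the substitutes for close pairs among the points of $x,y$ admissibly for all these triples at once. By (4.5) and $(*)$, there is thus a unique linear map $T_{xy}:B_1\to M_3$ with $T_{xy}(\{z\})=T(x,y,z)$ for allowed triples.

Now fix $x$ and $\zeta\in B_1$. There are at least four directions, so by $(*)$ we can write $\zeta=\{z\}$ with $z$ generic and sharing no direction with $x$. Then $(x,y,z)$ is allowed for every generic $y$. Hence $T_{xy}(\zeta)=T_{xz}(\{y\})$ is a linear function of $\{y\}$. By symmetry, $T$ defines a symmetric trilinear map on $B_1$.

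*Steinberg relations.* If $x=u\ell_i/\ell_k$ is generic, then $1-x=v\ell_j/\ell_k$, where $i,j,k$ have distinct directions. Here $u=d_{jk}/d_{ji}$ and $v=d_{ik}/d_{ij}$. Thus $\hat x\cdot\widehat{1-x}=r_{ijk}=0$, and $T(\{x\},\{1-x\},-)=0$.

If $y$ and $1-y$ are non-generic units, choose any generic $x$. Direct expansion gives the five-term relation: the products $\{z\}\{1-z\}$ for
$$z=y,\quad x,\quad xy,\quad \frac{1-x}{1-xy},\quad \frac{1-y}{1-xy}$$
sum to zero in $\operatorname{Sym}^2(B_1)$. The last four units are generic, since their residues are nonconstant fractional linear functions of $\bar x$ over $\kappa$. So $T(\{y\},\{1-y\},-)=0$ as well.

Thus $T$ induces a map $B_3\to M_3$. For $\alpha\in A_1$, formula (4.5) gives $T_{xy}(\alpha)=\alpha\cdot(\{x\}\{y\})$. Such elements span $M_3$, so $T$ is a left inverse of $M_3\to B_3$.

### Step 5. The retraction

For $b\in B_1$, define an $A$-linear map $A\otimes(B_0\oplus B_1)\to M$ by $1\mapsto b$ and $c\mapsto bc\in M_2$ for $c\in B_1$. It lifts multiplication by $b$ on $B$. The relations of $M$ have degree at most 2, and $M\to B$ is injective in degrees at most 3. So this map descends to an endomorphism $m_b$ of $M$.

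The map $b\mapsto m_b$ is additive. Checking on generators shows that $m_{\{x\}}m_{\{1-x\}}=0$, and that $m_a$ is the given action of $a$ when $a\in A_1$. Hence the $A$-module structure of $M$ extends to a $B$-module structure.

Finally, define an $A$-linear map $A\otimes(B_0\oplus B_1)\to A$ by $1\mapsto1$ and $\{x\}\mapsto\{N_{R'/R}x\}$. By the projection formula, it is compatible with corestriction $H^*(R')\to H^*(R)$. By (b), it descends to $N:M\to A$. The map $\beta\mapsto N(\beta\cdot1)$ is a retraction of $A\to B$. This proves Proposition 4.1. ∎

## 5. Local rings of affine space

Let $R$ be a regular local ring with infinite residue field. Let $\mathcal M\subset R[t]$ be the set of polynomials with unit leading coefficient. Two of them are *coprime* if their reductions in $\kappa[t]$ are coprime, or equivalently if they generate the unit ideal. A *prime* is a monic irreducible polynomial $\pi$, and we put $E_\pi=R[t]/(\pi)$. A finite set $\Sigma$ of primes is *transversal* if its product has separable reduction.

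For transversal $\Sigma$, let $\Gamma_\Sigma$ be the group of rational functions generated by $R^\times$, by $\Sigma$, and by the monic polynomials coprime to all members of $\Sigma$.

We use Serre's description of residues. The ring $E_\pi$ is a semilocal domain with infinite residue fields, so (a) holds for it [K, §2]. For $\pi\in\Sigma$ and $g=\pi^iu\in\Gamma_\Sigma$, with $\pi$ not occurring in $u$, put
$$s_\pi(g)=\{u\bmod\pi\}+i\xi\ \in\ k_*(E_\pi)[\xi]/(\xi^2+\rho\xi).$$
Similarly, over $k_*(R)$, put $s_\infty(g)=\{\text{leading coefficient of }g\}+(\deg g)\xi$. Let $\partial_\pi(g_0,\dots,g_n)$ be the coefficient of $\xi$ in $\prod_js_\pi(g_j)$, and define $\partial_\infty$ likewise. As over fields, these residues are symmetric and multilinear, and they vanish on tuples containing a pair $g,1-g$ or $g,-g$.

Kerz [K, §4] proves that there is an exact sequence
$$0\to K^M_{n+1}(R)\to K^t_{n+1}(R)\xrightarrow{(\partial_\pi)}\bigoplus_\pi K^M_n(E_\pi)\to0.$$
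The middle group is generated by "feasible" tuples of rational functions, modulo multilinearity and the two relations just mentioned. A tuple of quotients of elements of $\mathcal M$ is feasible, in particular, if all its prime factors lie in one transversal set.

The residue at infinity vanishes on the first term. Hence there are maps $N_\pi:k_n(E_\pi)\to k_n(R)$ such that
$$\Psi_\Sigma:=\partial_\infty+\sum_{\pi\in\Sigma}N_\pi\partial_\pi$$
vanishes on tuples all of whose prime factors lie in $\Sigma$. Applying this to $(t,u_1,\dots,u_n)$ with $u_j\in R^\times$ gives $N_t=\mathrm{id}$.

We need a version in which some entries are not in general position with respect to each other.

**Lemma 5.1.** *Let $\Sigma$ be transversal and $r+s=n$. Let $G_0,G_1\in\mathcal M$ and $b_1,\dots,b_r\in\Gamma_\Sigma$ have all their prime factors in $\Sigma$. Let $a_1,\dots,a_s\in\mathcal M$ be coprime to every member of $\Sigma$. If $G_0\equiv G_1$ modulo $a=a_1\cdots a_s$, then*
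$$\Psi_\Sigma(G_0/G_1,\,b_1,\dots,b_r,\,a_1,\dots,a_s)=0.$$

*Proof.* We induct on $s$. The case $s=0$ was just stated.

Write $G_0-G_1=ac$. Choose an integer $e$, invertible in $\kappa$ and larger than the degrees of $G_0,G_1,c$. For $\lambda\in R$ put
$$h_0=t^e+\lambda,\qquad h_1=h_0+c,\qquad H=G_0+ah_0=G_1+ah_1.$$
These polynomials lie in $\mathcal M$. Their reductions are the numerators of $\varphi+\bar\lambda$, where $\varphi$ is $t^e$, $t^e+\bar c$ and $t^e+\bar G_0/\bar a$ respectively. Each $\varphi$ has nonzero derivative. So for all but finitely many $\bar\lambda$, the three reductions are separable and coprime to $a$ and to all members of $\Sigma$. Fix such a $\lambda$. Then $H$ is also coprime to $h_i$, because $H\equiv G_i\pmod{h_i}$.

Let $\Sigma_i$ be the transversal set obtained by adding the prime factors of $Hh_i$ to $\Sigma$. Put $g_i=G_i/H$ and $b=(b_1,\dots,b_r)$. Residues vanish at primes that occur in no entry, and $G_0/G_1=g_0/g_1$. It therefore suffices to prove $\Psi_{\Sigma_i}(g_i,b,a_1,\dots,a_s)=0$ for $i=0,1$.

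Since $1-g_i=ah_i/H$, we have
$$\begin{aligned}0&=\Psi_{\Sigma_i}(g_i,b,\,ah_i/H,\,a_2,\dots,a_s)\\&=\Psi_{\Sigma_i}(g_i,b,a_1,a_2,\dots,a_s)+\Psi_{\Sigma_i}(g_i,b,\,(-1)^{s-1}h_i/H,\,a_2,\dots,a_s).\end{aligned}$$
The second equality uses the relations for the pairs $a_j,-a_j$ with $j\ge2$. The last term vanishes by induction. ∎

**Proposition 5.2.** *Let $P=\mathbb Z[x_1,\dots,x_d]_{\mathfrak p}$ with $2\notin\mathfrak p$. Then $k_n(P)\to H^n(P)$ is injective.*

*Proof.* Assume $n\ge1$. There is a local homomorphism $P\to R$, with $R$ regular with infinite residue field, such that $k_*(P)\to k_*(R)$ is injective. Indeed, take $R=P$ if the residue field of $P$ is infinite. Otherwise take the union of an infinite tower of cubic extensions as in Proposition 4.1. This union is noetherian by EGA $0_{\mathrm{III}}$, 10.3.1.3, and hence regular.

Let $\gamma$ lie in the kernel. Write it as a sum of symbols with entries among polynomials $u_1,\dots,u_m\notin\mathfrak p$. Let $p\mathbb Z=\mathfrak p\cap\mathbb Z$. The ring $\mathbb Z[x]_{(p)}$ is a discrete valuation ring or a field. By (F) and Proposition 3.2, our sum vanishes in $k_n(\mathbb Z[x]_{(p)})$. It therefore vanishes in $k_n(\mathbb Z[x][1/f])$ for some $f\notin(p)$ divisible by all the $u_j$.

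Let $c\in R^d$ be the image of $(x_1,\dots,x_d)$. Since the residue field is infinite, there is $c'\in R^d$ with $f(c')\in R^\times$. Consider the substitution
$$\sigma:x\mapsto\frac{c+tc'}{1+t}.$$
It sends a polynomial $u$ of degree $e$ to $\tilde u/(1+t)^e$, where $\tilde u$ has constant term $u(c)$ and $t^e$-coefficient $u(c')$. Thus $\tilde f,\tilde u_j\in\mathcal M$ and $\tilde u_j(0)\in R^\times$.

Put $D=\big((1+t)\prod_j\tilde u_j\big)^n$. Choose
$$G_0=t(t-z_1)\cdots(t-z_l),\qquad l\ge\deg D,$$
where the $\bar z_i$ are distinct, nonzero, and not roots of the reduction of $D\tilde f$. Then $G_0$ is coprime to $D$. For a unit $\lambda$ with residue outside a finite set, $G_1=G_0+\lambda D$ has separable reduction and is coprime to $G_0D\tilde f$.

Let $\Sigma$ be the set of prime factors of $G_0G_1$. Lemma 5.1 with $r=0$ and multilinearity give $\Psi_\Sigma(G_0/G_1,\sigma\gamma)=0$. Since $s_\infty(G_0/G_1)=0$, this reads
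$$\sum_{\pi\in\Sigma}N_\pi(\sigma\gamma\bmod\pi)=0.$$
For $\pi\ne t$, the substitution induces a ring map $\mathbb Z[x][1/f]\to E_\pi$, so the corresponding term is zero. The term for $\pi=t$ is the image of $\gamma$ in $k_n(R)$. Hence $\gamma=0$. ∎

## 6. Proof of Theorem A(3)

By (J), it suffices to show that $k_n(R)\to H^n(R)$ is injective. Both functors commute with filtered colimits. We may therefore assume that $R$ is a quotient of a ring $P$ as in Proposition 5.2.

Let $\alpha$ lie in the kernel. Lift it to $\tilde\alpha\in k_n(P)$, with image $\zeta\in H^n(P)$. The double $P\times_RP$ is a local ring. Its spectrum is the union of two closed copies of $\operatorname{Spec}P$, which meet in $\operatorname{Spec}R$. By the Mayer–Vietoris sequence of this closed cover, some class in $H^n(P\times_RP)$ restricts to $(\zeta,0)$.

By (J), this class comes from an element $\beta\in k_n(P\times_RP)$. Let $\beta_1,\beta_2\in k_n(P)$ be its two projections. Then $\tilde\alpha-\beta_1+\beta_2$ vanishes in $H^n(P)$, so it is zero by Proposition 5.2. Its image in $k_n(R)$ is $\alpha$, so $\alpha=0$. ∎

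## 7. Proof of Theorem A(1) and (2)

We follow the strategy of Arason and Elman [AE] for fields: use signatures in large degrees, then descend.

Let $J_n=\ker\Theta_n$. By A(3), any $x\in J_n$ vanishes in $K^W_n/\eta K^W_{n+1}=k_n$. So $x=\eta y$, and $\Theta_{n+1}(y)=\Theta_n(x)=0$ in $W(R)$. Thus
$$J_n=\eta J_{n+1}\quad\text{for all }n.\tag{7.1}$$

**Reduction to smooth rings.** We use Hoobler's henselization trick [H]. By passing to colimits, assume $R=P/\mathfrak a$ with $P$ as above. Let $P^h$ be the henselization of the pair $(P,\mathfrak a)$. The map $P^h\to R$ is a local surjection and is bijective on square classes of units. Every pair of units $(a,1-a)$ lifts to $P^h$.

By Lemma 2.1 and (RS), the map $P^h\to R$ therefore induces isomorphisms on $K^W_*$, on $W$, and on each $I^n$. The ring $P^h$ is a filtered colimit of local rings of smooth $\mathbb Z[1/2]$-algebras. So we may assume that $R$ is such a ring. Let $F$ be its fraction field.

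**Shortening Pfister forms.** Choose $d\in R^\times$ which is a sum of squares and such that $-\bar d$ is not a square in $\kappa$. If $-1$ is not a square in $\kappa$, take $d=1$. Otherwise every element of $\kappa$ is a sum of two squares, and the finitely generated field $\kappa$ contains a non-square.

The ring $R'=R[\sqrt{-d}]$ is local and essentially smooth, and its fraction field $F'$ has no orderings. By (F), choose $n_0\ge2$ such that $I^{n_0}(F')=0$ and signatures detect $I^{n_0}(F)$.

We claim that every $m$-fold Pfister form $\phi$ over $R$ with $m\ge n_0$ satisfies
$$\phi\cong\langle\!\langle-d,b_2,\dots,b_m\rangle\!\rangle\quad\text{for some }b_i\in R^\times.\tag{7.2}$$

By (J), $\phi_{R'}$ is hyperbolic. The reduction $\bar\phi$ therefore contains a multiple of $\langle1,\bar d\rangle$. This is standard if $\bar\phi$ is anisotropic. Otherwise $\bar\phi$ is hyperbolic of dimension at least 4, and contains every binary form. Hence $\bar\phi$ has an isotropic vector $\bar x+\sqrt{-d}\,\bar y$ with $\bar\phi(\bar y)\ne0$.

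Using hyperbolic coordinates, lift it to an isotropic vector $x+\sqrt{-d}\,y$ over $R'$. Then $x$ and $y$ are orthogonal, $c=\phi(y)$ is a unit, and $\phi(x)=cd$. We have $c\phi\cong\phi$ over $F$, and hence over $R$ by (J) and Witt cancellation. So $\phi$ contains $\langle1,d\rangle$, and (P) gives (7.2).

**Large degrees.** Fix $n\ge n_0$. For units $a_i\in R^\times$, let $X(a_1,\dots,a_m)$ be the set of orderings of $F$ in which all $a_i$ are negative. Call such sets *basic*. The signature of $\langle\!\langle a_1,\dots,a_m\rangle\!\rangle$ is $2^m$ times the indicator function of this set.

By (7.2), and by adding entries $-1$, every basic set can be written with exactly $n-1$ entries, and also with exactly $n$. Two $n$-tuples defining the same set give isometric Pfister forms over $F$, and hence over $R$ by (J). By (d), the element
$$\nu\big(X(a_1,\dots,a_n)\big)=[\![a_1]\!]\cdots[\![a_n]\!]\in K^W_n(R)$$
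is therefore well defined. Also $\nu(\varnothing)=[\![1]\!]^n=0$.

Write a basic set as $Y=X(b_1,\dots,b_{n-1},-1)$. The identity $[\![-1]\!]=[\![a]\!]+[\![-a]\!]$ gives
$$\nu(Y)=\nu(Y\cap X(a))+\nu(Y\cap X(-a)).$$
By repeated subdivision, every element of $K^W_n(R)$ has the form $\sum m_j\nu(Y_j)$, with the $Y_j$ nonempty, basic and pairwise disjoint. Its image in $I^n(R)$ has signature $2^nm_j$ on $Y_j$. Hence $J_n=0$ for $n\ge n_0$. By (7.1), $J_n=0$ for all $n$. This proves A(2).

**The fibre product.** Let $R$ again be arbitrary, and let $\Upsilon:K^{MW}_n(R)\to I^n(R)$ be the natural map. If $\Phi_n(x)=0$, then $x=\eta y$ with $\Upsilon(y)=0$. By A(2), $y\in(h)$, so $x=0$.

Given $(\phi,z)$ in the fibre product, lift $z$ to $x\in K^{MW}_n(R)$. Then $\phi-\Upsilon(x)$ lies in $I^{n+1}(R)$, so it equals $\Upsilon(y)$ for some $y$ of degree $n+1$. Now $\Phi_n(x+\eta y)=(\phi,z)$. This proves A(1). ∎

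## 8. Proof of Theorem B

Let $R$ be as in Theorem B, and put
$$\omega=\eta[1+x_1]\cdots[1+x_9]\in K^{MW}_8(R).$$
It vanishes in $K^M_8(R)$. We show that it vanishes in $W(R)$ but is nonzero.

**Vanishing in the Witt ring.** Suppose first that $\kappa\ne\mathbb F_2$, and choose a square $\lambda\in\kappa\setminus\{0,1\}$. For a local $\kappa$-algebra $S$, let $\widetilde W(S)$ be the quotient of $\mathbb F_2[S^\times/S^{\times2}]$ by the elements $(1+\langle a\rangle)(1+\langle1-a\rangle)$. This ring maps to $W(S)$. Put $t_x=1+\langle1+x\rangle$ for $x$ in the maximal ideal.

Let $\mathfrak j\subset S$ be an ideal with $\mathfrak j^2=0$. We claim that
$$t_xt_yt_z=0\qquad(x,y,z\in\mathfrak j).\tag{8.1}$$
We have $t_{x+y}=t_x+t_y+t_xt_y$. The defining relation for $a=\lambda(1+x)/(1+\lambda)$ gives $t_xt_{\lambda x}=0$. Replacing $x$ by $x+y$ gives $t_xt_{\lambda y}=t_{\lambda x}t_y$. Replacing $y$ by $y+z$ in this last identity gives
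$$t_{\lambda x}t_yt_z=t_xt_{\lambda y}t_{\lambda z}=t_{\lambda^2x}t_yt_z.$$
Since $t_{\lambda x}+t_{\lambda^2x}=t_{(\lambda+\lambda^2)x}$ and $\lambda+\lambda^2\ne0$, equation (8.1) follows.

The kernel $\mathfrak b$ of $\widetilde W(R)\to\widetilde W(R/\mathfrak m^2)$ is generated by the $t_y$ with $y\in\mathfrak m^2$. Applying (8.1) to $\mathfrak m^2\subset R$ gives $\mathfrak b^3=0$. Applying it to $\mathfrak m/\mathfrak m^2$ shows that every product of three of the $t_{x_i}$ lies in $\mathfrak b$. Hence $t_{x_1}\cdots t_{x_9}=0$, so $\omega$ vanishes in $W(R)$.

If $\kappa=\mathbb F_2$, the map $W(R)\to W(R\otimes\mathbb F_8)$ is injective. Indeed, the Scharlau transfer along the trace is a retraction, because the trace form has odd rank and $W(\mathbb F_2)=\mathbb Z/2$. So the same conclusion holds.

**Nonvanishing.** Let $C=\kappa[\eta,e_1,\dots,e_9]/(e_1^2,\dots,e_9^2)$, in which $\eta$ is not a zero divisor. For a polynomial $a$ with $a(0)\ne0$, define $\delta(a)\in(e_1,\dots,e_9)$ by
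$$a(\eta e_1,\dots,\eta e_9)=a(0)\big(1+\eta\,\delta(a)\big).$$
Modulo $\eta^2$, this depends only on the class of $a$ in $R$.

We have $\delta(ab)=\delta(a)+\delta(b)+\eta\delta(a)\delta(b)$ and $2+\eta\delta(-1)=0$. If $a(0)\ne0,1$, then $\delta(1-a)$ is a scalar multiple of $\delta(a)$, and $\delta(a)^2=0$ in characteristic 2. Thus $[a]\mapsto\delta(a)$ and $\eta\mapsto\eta$ define a ring homomorphism $K^{MW}_*(R)\to C/(\eta^2)$. It sends $\omega$ to $\eta e_1\cdots e_9\ne0$. ∎

## References

[AE] J. K. Arason, R. Elman, *Powers of the fundamental ideal in the Witt ring*, J. Algebra 239 (2001).

[C] R. Carlier, *Milnor-Witt K-theory and Witt K-theory of a field*, arXiv:2306.16985.

[EKM] R. Elman, N. Karpenko, A. Merkurjev, *The algebraic and geometric theory of quadratic forms*, AMS Colloquium Publications 56, 2008.

[G] H. Gillet, *Gersten's conjecture for the K-theory with torsion coefficients of a discrete valuation ring*, J. Algebra 103 (1986).

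[GSZ] S. Gille, S. Scully, C. Zhong, *Milnor-Witt K-groups of local rings*, Adv. Math. 286 (2016); arXiv:1501.07631.

[H] R. Hoobler, *The Merkuriev–Suslin theorem for any semi-local ring*, J. Pure Appl. Algebra 207 (2006).

[J] J. A. Jacobson, *Cohomological invariants for quadratic forms over local rings*, Math. Ann. 370 (2018).

[K] M. Kerz, *The Gersten conjecture for Milnor K-theory*, Invent. Math. 175 (2009), 1–33.

[L] M. Lüders, *On the relative Gersten conjecture for Milnor K-theory in the smooth case*, arXiv:2010.02622.

[M] F. Morel, *Sur les puissances de l'idéal fondamental de l'anneau de Witt*, Comment. Math. Helv. 79 (2004).

[OVV] D. Orlov, A. Vishik, V. Voevodsky, *An exact sequence for $K^M_*/2$ with applications to quadratic forms*, Ann. of Math. 165 (2007).

[RS] R. Rogers, M. Schlichting, *On the presentation of the Grothendieck-Witt group of symmetric bilinear forms over local rings*, arXiv:2311.03962.

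[V] V. Voevodsky, *Motivic cohomology with $\mathbb Z/2$-coefficients*, Publ. Math. IHÉS 98 (2003).
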